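\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{subsection}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\Bbbk}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\eu}{\mathbf{eu}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\ov}{\overline}
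\newcommand{\ep}{\epsilon}
\newcommand{\hi}{\mathrm{Hilb}(n)}
\newcommand{\St}{\mathrm{St}}
\newcommand{\triv}{\mathsf{triv}}
\newcommand{\sign}{\mathsf{sign}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\bt}{bot}

\begin{document}

\title[Stable sheaves and bigraded characters]{Rational Cherednik algebras and Hilbert schemes:\\ stable sheaves and bigraded characters in category $\OO$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider category $\OO_c$ for the type $A_{n-1}$ rational Cherednik algebra at a real parameter $c>0$. We write down an explicit good filtration on every standard and every simple module and determine the resulting sheaves on the Hilbert scheme $\hi$. In particular:
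\begin{itemize}
\item These sheaves are Cohen--Macaulay, and their tensor products with the dual Procesi bundle have no higher cohomology. For standard modules they are categorical stable envelopes.
\item The bigraded characters of the standard modules form the $K$-theoretic stable basis. This basis is therefore Schur positive at every positive slope. Both statements were conjectured by Gorsky and Negu\c{t}.
\item The bigraded character of every simple module is an explicit Kazhdan--Lusztig combination of stable basis elements.
\end{itemize}
This extends to all simple modules the theorem of Gordon and Stafford on the finite dimensional module at $c=k+1/n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}\label{i-open}
Fix $n\geq 2$. Let $W=\mathfrak S_n$ act on its reflection representation $\h$, and let $H_c$ be the corresponding rational Cherednik algebra. In this introduction $c$ is a positive real number. As $H_c\cong H_{-c}$, this covers every case in which the category $\OO_c$ is not semisimple. Our purpose is to find the sheaves on the Hilbert scheme $\hi$, and the bigraded characters, that belong to the standard modules $\Delta_c(\lambda)$ and the simple modules $L_c(\lambda)$.

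A module $N$ with a good filtration $\Gamma$ can be carried to $\hi$ in two ways. For $c\notin\frac12+\Z$, the $\Z$-algebra of Gordon and Stafford \cite{GS1,GS2} produces a coherent sheaf $\widehat\Phi_\Gamma(N)$. The equivalence $\Psi$ of Bridgeland--King--Reid and Haiman produces a complex $\Psi(\gr_\Gamma N)$. Let $\PP$ be the Procesi bundle, $\LL=\OO_{\hi}(1)$, and $\mathrm Z_n$ the punctual Hilbert scheme. The main results of \cite{GS2} compute the support cycle of $\widehat\Phi(\Delta_c(\lambda))$ and give bigraded isomorphisms
\begin{equation}\label{GS-iso}
\gr L_{k+1/n}(\triv)\ \cong\ \mathrm H^0(\mathrm Z_n,\,\PP^*\otimes\LL^k).
\end{equation}
That paper asks for the sheaf attached to $L_{m/n}(\triv)$ under a natural filtration, and whether $\widehat\Phi$ and $\Psi$ agree \cite[(5.5), (4.12)]{GS2}.

\subsection{}\label{i-history}
Subsequent progress concerns modules of minimal support. Using Hodge modules, Ma \cite{Ma} found the bigraded character of each finite dimensional module $L_{m/n}(\triv)$, together with a corresponding sheaf. Boixeda Alvarez, Hameister and Ma \cite{BHM} extended this to the minimally supported modules at $c=m/n$ with $m,n$ not necessarily coprime. In these papers the analogue of \eqref{GS-iso}, with the vanishing of higher cohomology, is proved for the hook isotypic components of $\PP^*$, and in \cite{Ma} also for $m\gg0$. The general case is left as a conjecture.

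A prediction for the whole category is due to Bezrukavnikov and Okounkov: the standard modules should give the $K$-theoretic stable basis of Maulik and Okounkov at slope $c$. Gorsky and Negu\c{t} formulated this as a statement about filtrations \cite[Conjecture~6.5]{GN}, and were led to a generalisation of Macdonald positivity \cite[Section~6]{GN}.

\subsection{}\label{i-filt}
Our filtration is elementary. For every $z\in\C$ identify $\Delta_z(\lambda)$ with $\C[\h]\otimes\lambda$, so that $y\in\h$ acts by a Dunkl operator $y(z)$ depending linearly on $z$. Call a rational function $f(z)$ with values in $\C[\h]_d\otimes\lambda$ {\it admissible} if
\begin{itemize}
\item all its poles in $\C$ lie in the open interval $(0,c)$, and
\item $y_1(z)\cdots y_d(z)f(z)$ is a polynomial in $z$ for all $y_1,\dots,y_d\in\h$.
\end{itemize}
For $k\in\Z$ put
\[
F_k\Delta_c(\lambda)=\mathrm{span}\{\,f(c)\ :\ f \text{ is admissible and } f(z)=O(z^k)\text{ as }z\to\infty\,\},
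\]
and give $L_c(\lambda)$ the quotient filtration. A vector of polynomial degree $d$ in the $k$th layer of $\gr_F$ is assigned the weight $s^d(st)^k$.

\subsection{}\label{i-sheaves}
For generic real $m$, a condition on the torus weights at the fixed points of $\hi$ singles out one complex $\FF^m_\lambda$ for each partition $\lambda$; see \eqref{stable-def}. Its class in equivariant $K$-theory is the stable basis element of slope $m$. We write $c-$ and $c+$ for slopes just below and just above $c$. There is a canonical map $\FF^{c-}_\lambda\to\FF^{c+}_\lambda$.

\begin{thm}{\rm (Theorems~\ref{vanishing} and \ref{simple}, Propositions~\ref{standard} and \ref{compare})}
Let $c>0$ and $\lambda\vdash n$.
\begin{enumerate}
\item The complexes $\FF_\lambda^{c\pm}$ are Cohen--Macaulay sheaves of dimension $n-1$, and so is the image $\II^c_\lambda$ of $\FF^{c-}_\lambda\to\FF^{c+}_\lambda$.
\item The filtrations $F$ are good, $\Psi(\gr_F\Delta_c(\lambda))\cong\FF^{c-}_\lambda$ and $\Psi(\gr_FL_c(\lambda))\cong\II^c_\lambda$. If $c\notin\frac12+\Z$, these sheaves are also $\widehat\Phi_F(\Delta_c(\lambda))$ and $\widehat\Phi_F(L_c(\lambda))$.
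\item For every $k\geq0$ there are isomorphisms of $\C[\h\oplus\h^*]\ast W$-modules
\[
\gr_F\Delta_{c+k}(\lambda)\cong \mathrm H^0(\hi,\,\PP^*\otimes\LL^k\otimes\FF_\lambda^{c-}),\qquad
\gr_FL_{c+k}(\lambda)\cong \mathrm H^0(\hi,\,\PP^*\otimes\LL^k\otimes\II_\lambda^{c}),
\]
which multiply weights by $s^{kn(\lambda)}t^{kn(\lambda^t)}$. The higher cohomology groups vanish.
\end{enumerate}
\end{thm}

When $c=1/n$ and $\lambda=(n)$ one has $\II^c_\lambda=\OO_{\mathrm Z_n}$, and (3) takes the form \eqref{GS-iso}.

\subsection{}\label{i-char}
Write $\ch$ for the bigraded Frobenius character, and let $\St^m_\lambda$ be the stable basis element of slope $m$, regarded as a symmetric function by means of $\Psi^{-1}$. Let $d_{\lambda\mu}(v)$ be the graded decomposition numbers of $\OO_c$; these are known parabolic Kazhdan--Lusztig polynomials, see \eqref{catO}. Let $\kappa_\lambda$ be the sum of the contents of $\lambda$ and $h(x)$ the hook length of a box $x$. Set
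\begin{equation}\label{nu}
v=(st)^{1/2},\qquad a=(s/t)^{1/2},\qquad
\nu_\lambda=a^{-c\kappa_\lambda}\,v^{\,\sum_{x\in\lambda}\lfloor c\,h(x)\rfloor}.
\end{equation}

\begin{thm}{\rm (Theorem~\ref{characters})}
For all $c>0$ and $\lambda\vdash n$ one has $\ch\gr_F\Delta_c(\lambda)=\St^{c-}_\lambda$, and
\[
\nu_\lambda\St^{c-}_\lambda=\sum_\mu d_{\lambda\mu}(v)\,\nu_\mu\ch\gr_FL_c(\mu),\qquad
\nu_\lambda\St^{c+}_\lambda=\sum_\mu d_{\lambda\mu}(v^{-1})\,\nu_\mu\ch\gr_FL_c(\mu).
\]
In particular the stable basis is Schur positive at every positive slope.
\end{thm}

The matrix $(d_{\lambda\mu})$ is unitriangular, so the first formula gives the bigraded character of every simple module. The two formulas together show that crossing a wall acts on the stable basis by the Leclerc--Thibon involution. This was the main conjecture of \cite{GN}, and Kononov and Smirnov derived it from 3D mirror symmetry \cite{KS}. We do not use their result.

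\subsection{}\label{i-all}
The same methods apply to arbitrary objects of $\OO_c$, and they answer \cite[(4.12), Question~1]{GS2}.

\begin{prop}{\rm (Theorems~\ref{vanishing} and \ref{simple}, Proposition~\ref{compare})}
\begin{enumerate}
\item There is an exact functor from $\OO_c$ to $\C^*$-equivariant Cohen--Macaulay sheaves on $\hi$ (with formal shifts of weights allowed) that is bijective on all $\Hom$ and $\Ext$ groups.
\item If $c\notin\frac12+\Z$, every $N\in\OO_c$ has a good filtration $\Gamma$ with $\Psi(\gr_\Gamma N)\cong\widehat\Phi_\Gamma(N)$.
\item There are good filtrations on $\Delta_c(\sign)$ for which this isomorphism fails.
\end{enumerate}
\end{prop}

We do not compare $F$ with the Hodge filtrations of \cite{Ma,BHM}. Thus the vanishing conjectured there is proved here for the sheaves $\II_\lambda^c$, but we do not identify these with the sheaves of those papers. Nor do we study the behaviour of $F$ under induction and restriction.

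\subsection{}\label{i-method}
The key step is Theorem~\ref{wall}, which says that the objects $\FF^{c-}_\lambda$ generate a copy of $D^b(\OO_c)$. Given this, cohomology vanishing propagates towards larger slopes and the Cohen--Macaulay property towards smaller ones.

Several of the ideas have earlier sources. That the walls for stable envelopes should match those for quantisations in characteristic $p$ is an idea of Bezrukavnikov and Okounkov, see \cite{Ok2}. It builds on localisation theorems such as \cite{BFG}. Su, Zhao and Zhong carried it out for the Springer resolution \cite{SZZ}, and Losev found characteristic zero categories $\OO$ inside modular ones \cite{Lo}. Defining stable envelopes in the derived category by weight windows goes back to Halpern-Leistner, Maulik and Okounkov, and Lemma~\ref{window} is a form of the window argument of \cite{HL}. The deformation of tilting objects in \eqref{shift} follows the method of Gordon and Losev \cite{GL}. The definition of $F$ was suggested by the wall-crossing of Hodge filtrations studied by Davis and Vilonen \cite{DV}, although we use no Hodge theory directly.

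\subsection{Plan}
Section~\ref{S-back} fixes notation and lists the results that we quote. The complexes $\FF^m_\lambda$ are constructed in Section~\ref{S-stable} and deformed in Section~\ref{S-def}. In Section~\ref{S-wall} we pass to characteristic $p$ to identify the category attached to a wall, and deduce the vanishing theorem. Filtrations are treated in Section~\ref{S-filt} and characters in Section~\ref{S-char}.

\section{Cherednik algebras, exceptional families and the Hilbert scheme}\label{S-back}

\subsection{The universal algebra}\label{univ}
Partitions of $n$ label the irreducible representations of $W$, with $\triv=(n)$. Put $n(\lambda)=\sum(i-1)\lambda_i$. The sum of the transpositions acts on $\lambda$ by $\kappa_\lambda=n(\lambda^t)-n(\lambda)$. We write $\mu<\lambda$ to mean $\kappa_\mu<\kappa_\lambda$; this refines the dominance order. Every nonzero difference $\kappa_\lambda-\kappa_\mu$ divides
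\[
D=(n(n-1))!\,.
\]
The elements of $\frac1D\Z$ are called {\it walls}, and all other real numbers are called {\it slopes}.

Let $S=\C[\hbar,\bc]$. The algebra $\bH$ is the quotient of $S\otimes T(\h\oplus\h^*)\ast W$ by the relations $[x,x']=[y,y']=0$ and
\begin{equation}\label{relation}
[y,x]=\hbar\,x(y)-\bc\sum_{\alpha>0}\alpha(y)\,x(\alpha^\vee)\,r_\alpha\qquad(x,x'\in\h^*,\ y,y'\in\h),
\end{equation}
where $r_\alpha$ is the reflection in the root $\alpha$. It has the PBW property, and conversely any commutator with values in $\C W$ that gives the PBW property has this form \cite[Theorem~1.3]{EG}. The standard modules are $\bD(\lambda)=\bH\otimes_{\C[\h^*]\ast W}\lambda=S[\h]\otimes\lambda$.

Give $\h^*$ weight $s$, give $\h$ weight $t$, and give $\hbar,\bc$ weight $st$. A weight $s^d(st)^k$ is said to have {\it Euler degree} $d$ and {\it order} $k$. In modules we allow $d\in\R$, and $\chi M$ denotes $M$ with its weights multiplied by a monomial $\chi$. Put
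\[
\sigma_c=\bc-c\hbar,\qquad \ov H=\bH/(\hbar,\bc)=\C[\h\oplus\h^*]\ast W,\qquad H_c=\bH/(\hbar-1,\bc-c).
\]
Then $\bH/(\sigma_c)$ is the Rees algebra of $H_c$ for the order filtration. Its finitely generated bigraded modules without $\hbar$-torsion are the Rees modules of good filtrations on Euler-graded $H_c$-modules.

\subsection{}\label{nakayama}
Let $\DD(\bH)$ and $\DD(\ov H)$ be the bounded derived categories of finitely generated bigraded modules, and $\DD(H_c)$ that of finitely generated Euler-graded modules. The three algebras have finite global dimension. The derived specialisations of $M\in\DD(\bH)$ are written $\ov M\in\DD(\ov H)$ and $M|_c\in\DD(H_c)$.

By $\RHom$ we mean the sum over all weights, and $\RHom_0$ is its part of Euler degree zero; similarly for $\Hom$, $\Ext$ and $\End$. Both $\RHom$ and $\RHom_0$ commute with specialisation. Call an object {\it small} if each Euler-homogeneous component of its cohomology is finitely generated over the ground ring, which is $S$ or $\C$. If $N$ is small then $\RHom_0(M,N)$ is perfect over the ground ring.

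\begin{lem}
{\rm (1)} Let $M$ be an object of $\DD(\bH)$, or the complex $\RHom$ or $\RHom_0$ between two such objects. If $\ov M$ is zero, or small, then so is $M$. If $\ov M$ is concentrated in cohomological degree zero, then so is $M$, and $M$ is free over $S$.

{\rm (2)} If $N\in\DD(\ov H)$ and $\Ext^2_0(N,N)=0$, then $N\cong\ov M$ for some $M\in\DD(\bH)$.
\end{lem}

\begin{proof}
(1) The orders occurring in $M$ are bounded below. So $M$ has a minimal free resolution over $S$, whose generators are given by the cohomology of $\ov M$.

(2) Represent $N$ by a bounded complex of projectives $\ov H\otimes_WV^i$ and lift its differential to homogeneous maps $\partial$ between the modules $\bH\otimes_WV^i$. If $\partial^2\equiv0$ modulo $(\hbar,\bc)^k$, the obstruction to correcting $\partial$ so that $\partial^2\equiv 0$ modulo $(\hbar,\bc)^{k+1}$ lies in a sum of copies of $\Ext_0^2(N,N)$. For large $k$ the congruence forces $\partial^2=0$, because $\partial^2$ has order zero.
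\end{proof}

\subsection{The Euler element}\label{euler}
For dual bases $x_i$ and $y_i$ put $\eu=\sum x_iy_i-\bc\sum r_\alpha$. If $u\in\bH$ has Euler degree $d$ then $[\eu,u]=\hbar du$. Hence
\[
\theta=\eu-\hbar\cdot(\text{Euler degree})
\]
is an endomorphism of every graded module or complex, and it commutes with all morphisms of Euler degree zero. On $s^{-c\kappa_\lambda}\bD(\lambda)$ it is the scalar $-\kappa_\lambda\sigma_c$.

\subsection{Category $\OO_c$}\label{catO}
Let $c>0$. We grade each object of $\OO_c$ by the generalised eigenvalues of $\eu$ when we regard it as an object of $\DD(H_c)$. Thus, if $\Delta_c(\lambda)=\bD(\lambda)|_c$, the standard objects become $s^{-c\kappa_\lambda}\Delta_c(\lambda)$. Let $P_c(\mu)$ be the projective cover of $L_c(\mu)$, and let $B_c=\End(\bigoplus P_c(\mu))^{\mathrm{op}}$, with its idempotents $e_\mu$. We use the following facts.
\begin{enumerate}
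\item[(O1)] $\OO_c$ is a highest weight category for the order $<$. It has a duality fixing the simple objects. It is semisimple if $c$ is an integer or is not a wall \cite{GGOR}.
\item[(O2)] $\Ext$ groups in $\OO_c$ agree with those in the category of all $H_c$-modules \cite[Proposition~4.4]{Et}. By \eqref{euler} they are concentrated in Euler degree zero, so $D^b(\OO_c)$ is a full subcategory of $\DD(H_c)$.
\item[(O3)] The centre of $B_c$ is that of a Hecke algebra of $W$ \cite[Corollary~5.18]{GGOR}. Its dimension is therefore the number of partitions of $n$ \cite[Section~8.2]{GP}.
\item[(O4)] $B_c$ is Koszul \cite[Section~7]{RSVV}, \cite{We}. In particular it is a quadratic algebra, isomorphic to the associated graded algebra of its radical filtration.
\end{enumerate}
Define
\[
d_{\lambda\mu}(v)=\sum_k\,[\mathrm{rad}^k\Delta_c(\lambda)/\mathrm{rad}^{k+1}\Delta_c(\lambda):L_c(\mu)]\,v^k.
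\]
If $c$ has denominator $e\geq2$, this is the coefficient of $|\lambda^t\rangle$ in the canonical basis element $G(\mu^t)$ of the level one Fock space for $\widehat{\mathfrak{gl}}_e$ \cite{LT}, by \cite{RSVV,We}. We need this only to interpret the final formula.

\subsection{Exceptional families}\label{except}
A family $E=(E_\lambda)_{\lambda\vdash n}$ of small objects in one of our categories is {\it exceptional} if $\RHom_0(E_\lambda,E_\lambda)$ is the ground ring and $\RHom_0(E_\mu,E_\lambda)=0$ unless $\mu=\lambda$ or $\mu<\lambda$. Let $\langle E\rangle$ be the triangulated subcategory generated by the $E_\lambda$, together with their shifts by powers of $st$ in the bigraded case.

Consider the operation
\begin{equation}\label{mutate}
M\ \longmapsto\ \mathrm{Cone}\big(\RHom_0(E_\mu,M)\otimes^LE_\mu\to M\big).
\end{equation}
Apply it to $E_\lambda$ for all $\mu<\lambda$, in decreasing order of $\kappa_\mu$. The result is a map $E_\lambda\to E^\vee_\lambda$ whose cone lies in $\langle E_\mu:\mu<\lambda\rangle$, and $\RHom_0(E_\mu,E_\lambda^\vee)=0$ for all $\mu\neq\lambda$. These two properties determine the {\it dual family} $E^\vee$. Its formation therefore commutes with specialisation and with fully faithful triangulated functors. In a highest weight category the dual of the standard family is the costandard family.

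Over a field we need a second construction. Start with $M=E_\mu$. For each $\lambda>\mu$, in increasing order of $\kappa_\lambda$, replace $M$ by its universal extension by $\Ext^1_0(M,E_\lambda)^*\otimes E_\lambda$. Call the result $P_\mu(E)$. These objects generate $\langle E\rangle$. For the standard family of a highest weight category they are the indecomposable projectives \cite{DR}.

\subsection{The Hilbert scheme}\label{hilb}
We follow the conventions of \cite[Section~3]{GS2}. Thus $\tau:X=\hi\to(\h\oplus\h^*)/W$ is the crepant resolution, of dimension $2n-2$, with its action of $(\C^*)^2$. By \cite{BKR,Ha1,Ha2}, in the form given in \cite[Theorem~4.10]{GS2}, the functor
\[
\Psi(G)=(\PP\otimes^L_{\C[\h\oplus\h^*]}G)^W
\]
is an equivalence from $\DD(\ov H)$ to the equivariant derived category of $X$. It is linear over $\C[\h\oplus\h^*]^W$, and its inverse is $R\Gamma(X,\PP^*\otimes-)$.

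The fixed points are the monomial ideals $I_\mu$. We write $\FF|_\mu$ for the total cohomology of the derived fibre of $\FF$ at $I_\mu$. The following data are recalled in \cite[(3.15), (6.6)]{GS2}.
\begin{enumerate}
\item[(H1)] $\LL|_\mu$ has weight $\chi_\mu=s^{n(\mu)}t^{n(\mu^t)}$, of Euler degree $-\kappa_\mu$.
\item[(H2)] The cotangent space at $I_\mu$ is $T_\mu^+\oplus T_\mu^-$. The Euler degrees in $T^\pm_\mu$ are the numbers $\pm h(x)$ for $x\in\mu$, with one hook of length one omitted. They add up to $\pm N_\mu$, where $N_\mu=n(\mu)+n(\mu^t)+n-1$.
\item[(H3)] The graded multiplicity of $\lambda$ in $\PP|_\mu$ is $s^{n(\mu)}K_{\lambda\mu}(t,s^{-1})$. By \cite[VI.8]{Mac}, the weights $s^it^j$ of $\PP|_\mu$ therefore satisfy $0\leq i\leq n(\mu)$ and $0\leq j\leq n(\mu^t)$. The weight space for $s^{n(\mu)}$ is the representation $\mu$, and that for $t^{n(\mu^t)}$ is $\mu^t$.
\end{enumerate}

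The Bia\l{}ynicki-Birula decomposition for the Euler torus expresses $Z=\tau^{-1}(\h/W)$ as the disjoint union of the cells $C_\mu\cong\mathrm{Spec}\,\Sym T^+_\mu$. Since $\LL$ is ample, (H1) shows that $Z_{<\lambda}=\bigcup_{\mu<\lambda}C_\mu$ and $Z_{<\lambda}\cup C_\lambda$ are closed. The closure of $C_\mu$ is the component $Z_\mu$ of \cite[(6.4)]{GS2}. Under $\Psi$, complexes supported on $Z$ correspond to complexes on whose cohomology $\h$ acts nilpotently; these are small.

Since $Z$ has codimension $n-1$, the acyclicity lemma \cite{PS} gives the following.
\begin{enumerate}
\item[(H4)] A nonzero complex supported on $Z$ which is locally a complex of vector bundles in degrees $[1-n,0]$ is a Cohen--Macaulay sheaf of dimension $n-1$.
\end{enumerate}

\section{Stable objects on $\hi$}\label{S-stable}

\subsection{}\label{window}
Suppose that for each $\mu$ a closed interval of length $N_\mu$ has been chosen. We say that a complex $\FF$ {\it fits} if it is supported on $Z$ and, for each $\mu$, the Euler degrees of $\FF|_\mu$ lie in that interval. We then write $\tp_\mu\FF$ and $\bt_\mu\FF$ for the parts of $\FF|_\mu$ at the upper and lower endpoints.

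\begin{lem}
Suppose that $\FF$ and $\GG$ fit. The Euler degree zero part of the local cohomology of $R\mathcal Hom(\FF,\GG)$ along $C_\mu$ is, up to a shift, $\Hom(\tp_\mu\FF,\bt_\mu\GG)$. Hence $\RHom_0(\FF,\GG)$ is an iterated extension of shifts of these spaces.
\end{lem}

\begin{proof}
Put $\mathcal K=R\mathcal Hom(\FF,\GG)$ and let $\mathcal N$ be the normal bundle of $C_\mu$. The local cohomology has an exhaustive increasing filtration with subquotients
\[
R\Gamma\big(C_\mu,\ \mathcal K|_{C_\mu}\otimes\det\mathcal N\otimes\Sym^k\mathcal N\big)[1-n],\qquad k\geq0.
\]
As $\Sym T^+_\mu$ is positively graded, the $k$th subquotient is computed by a minimal free complex with underlying space
\[
(\FF|_\mu)^*\otimes\GG|_\mu\otimes\det(T_\mu^-)^*\otimes\Sym^k(T^-_\mu)^*\otimes\Sym T^+_\mu .
\]
The first two factors together have Euler degrees at least $-N_\mu$, and the third has degree $N_\mu$. Both $(T_\mu^-)^*$ and $T_\mu^+$ have positive degrees. So degree zero occurs only for $k=0$, and then only in $(\tp_\mu\FF)^*\otimes\bt_\mu\GG\otimes\det(T_\mu^-)^*$.
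\end{proof}

\subsection{Definition}\label{stable-def}
Put $J_\mu=[n(\mu)-N_\mu,\ n(\mu)]$ and let $m$ be a slope. A {\it stable object} with slope $m$ and label $\lambda$ is a $(\C^*)^2$-equivariant complex $\FF$ such that
\begin{enumerate}
\item[(S1)] on $X\smallsetminus Z_{<\lambda}$ it is isomorphic to $s^{n(\lambda)}\OO_{C_\lambda}$;
\item[(S2)] for every $\mu$, the Euler degrees of $\FF|_\mu$ lie in $J_\mu+m(\kappa_\lambda-\kappa_\mu)$.
\end{enumerate}
By (S1), $\FF|_\lambda=s^{n(\lambda)}\bigwedge^\bullet T^-_\lambda$, so $\tp_\lambda\FF$ and $\bt_\lambda\FF$ are one-dimensional. For $\mu<\lambda$ the endpoints in (S2) are not integers, so $\tp_\mu\FF=\bt_\mu\FF=0$. The conditions do not change while $m$ stays between two consecutive walls.

In $K$-theory, (S1) and (S2) become the support, normalisation and degree axioms that characterise the stable basis \cite[Section~9]{Ok1}, \cite[Section~4]{GN}. We define $\St^m_\lambda$ by applying $\ch\circ\,\Psi^{-1}$ to the unique class satisfying these axioms. Our $(s,t)$ is the $(q_2,q_1)$ of \cite{GN}. Working on $\mathrm{Hilb}^n\C^2=X\times\C^2$ would divide $\St^m_\lambda$ by $1-s$. Using $\PP$ in place of $\PP^*$ would replace $m$ by $m+1$, up to a monomial and a twist by $\sign$.

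\begin{lem}
A stable object with slope $m$ and label $\lambda$ is unique up to isomorphism. If it exists and is denoted by $\FF^m_\lambda$, then
\begin{equation}\label{period}
\LL\otimes\FF_\lambda^m\cong\chi_\lambda\FF^{m+1}_\lambda.
\end{equation}
\end{lem}

\begin{proof}
Let $\FF$ and $\FF'$ be two such objects. By Lemma~\ref{window}, restriction to $X\smallsetminus Z_{<\lambda}$ does not change $\RHom_0(\FF,\FF')$. So the isomorphism given by (S1) extends to a map $\FF\to\FF'$. Its cone $\mathcal C$ fits and has $\tp_\mu\mathcal C=0$ for all $\mu$. Thus $\RHom_0(\mathcal C,\mathcal C)=0$ and $\mathcal C=0$. Now \eqref{period} follows from (H1).
\end{proof}

\subsection{Lemma}\label{zero}
{\it If $0<|m|<1/D$, then $\FF^m_\lambda=\Psi(\C[\h]\otimes\lambda)$, and this is a Cohen--Macaulay sheaf.}

\begin{proof}
The object $\FF=\Psi(\C[\h]\otimes\lambda)$ is the Koszul complex $(\PP\otimes\bigwedge^\bullet\h\otimes\lambda)^W$. By (H4) it is a Cohen--Macaulay sheaf. By (H3), the fibre of the Koszul complex at $I_\mu$ has Euler degrees in $J_\mu$. The upper endpoint is attained only on $s^{n(\mu)}(\mu\otimes\lambda)^W$, and the lower endpoint only on $(\mu^t\otimes\sign\otimes\lambda)^W$. Both spaces vanish unless $\mu=\lambda$. This gives (S2).

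By \cite[Lemma~6.3 and Theorem~6.7]{GS2}, the cycle of $\FF$ is $\sum_\mu K_{\lambda\mu}[Z_\mu]$. So, away from $Z_{<\lambda}$, the sheaf $\FF$ is Cohen--Macaulay of generic length one along the smooth variety $C_\lambda$. It is thus a line bundle on $C_\lambda$. By (S2) its generator has Euler degree $n(\lambda)$, and so it has weight $s^{n(\lambda)}$ by the first paragraph.
\end{proof}

\subsection{Proposition}\label{exist}
{\it The stable objects $\FF^m_\lambda$ exist for all slopes $m>0$. For every real $w>0$ the family $s^{-w\kappa_\lambda}\FF^{w-}_\lambda$ is exceptional, and its dual family is $s^{-w\kappa_\lambda}\FF^{w+}_\lambda$.}

\begin{proof}
We argue by induction over the walls, starting from Lemma~\ref{zero}. Suppose that the objects $\EE_\lambda=s^{-w\kappa_\lambda}\FF^{w-}_\lambda$ exist. They all fit the intervals $J_\mu-w\kappa_\mu$, and hence so does every $\GG\in\langle\EE\rangle$. As the slope is less than $w$, we have $\tp_\mu\EE_\lambda=0$ for $\mu\neq\lambda$. Lemma~\ref{window} then shows that $\RHom_0(\EE_\mu,\GG)$ is a shift of $\bt_\mu\GG$.

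It follows that $\EE$ is exceptional and that $\bt_\mu\EE^\vee_\lambda=0$ for $\mu\neq\lambda$. The latter says that $s^{w\kappa_\lambda}\EE_\lambda^\vee$ satisfies (S2) for the slope $w+$. It satisfies (S1) because the cone of $\EE_\lambda\to\EE^\vee_\lambda$ is supported on $Z_{<\lambda}$.
\end{proof}

We write $G^m_\lambda=\Psi^{-1}(\FF^m_\lambda)\in\DD(\ov H)$. At this stage both $G^m_\lambda$ and $\FF_\lambda^m$ are only known to be complexes.

\section{Deformations and the shift functor}\label{S-def}

\subsection{Proposition}\label{deform}
{\it For slopes $m>0$ there are small objects $\bR^m_\lambda\in\DD(\bH)$, constant between walls, with $\bR^{0+}_\lambda=\bD(\lambda)$ and $\ov{\bR}{}^m_\lambda=G^m_\lambda$. They have the following properties for every real $w>0$.
\begin{enumerate}
\item The family $\bE_\lambda=s^{-w\kappa_\lambda}\bR^{w-}_\lambda$ is exceptional, with dual family $s^{-w\kappa_\lambda}\bR^{w+}_\lambda$.
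\item The endomorphism $\theta$ acts on $\bE_\lambda$ and on $\bE^\vee_\lambda$ by $-\kappa_\lambda\sigma_w$.
\item The map $\bR^{w-}_\lambda\to\bR^{w+}_\lambda$ is an isomorphism after inverting $\sigma_w$. Its cone has only positive Euler degrees.
\end{enumerate}}

\begin{proof}
Suppose that $\bR^{w-}_\lambda$ has been constructed, that it has only nonnegative Euler degrees, and that $\theta$ acts on it by $-\bc\kappa_\lambda$. The family $\bE$ is exceptional by Proposition~\ref{exist} and Lemma~\ref{nakayama}. Define $\bR^{w+}_\lambda$ by (1). It specialises to $G^{w+}_\lambda$ by \eqref{except}.

Since $\theta$ is natural, $(\kappa_\lambda-\kappa_\mu)\sigma_w$ kills $\Ext^*_0(\bE_\mu,\bE_\lambda)$. So the operations \eqref{mutate} do nothing once $\sigma_w$ is inverted. The cone in (3) is built from the objects $s^{w(\kappa_\lambda-\kappa_\mu)}\bR^{w-}_\mu$ with $\mu<\lambda$, which proves (3). Finally $\End_0(\bE^\vee_\lambda)=\Hom_0(\bE_\lambda,\bE_\lambda^\vee)=S$, so $\theta$ acts by the same scalar on $\bE_\lambda$ and $\bE_\lambda^\vee$.
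\end{proof}

In particular $\bR^m_\lambda|_c=\Delta_c(\lambda)$ unless $c$ is a wall in $(0,m)$, in which case $\bR^m_\lambda|_c=\bR^{c+}_\lambda|_c$.

\subsection{}\label{shift}
Tensoring with $\LL$ also deforms.

\begin{prop}
There is a tilting complex $\bT\in\DD(\bH)$ such that $\bH'=\End(\bT)^{\mathrm{op}}$ is the algebra \eqref{relation} with parameters $(\hbar,\bc-\hbar)$, and such that $\RHom(\bT,\chi_\lambda\bR^{1-}_\lambda)$ is the standard $\bH'$-module labelled by $\lambda$.
\end{prop}

\begin{proof}
The object $\Psi^{-1}(\LL\otimes\PP)$ is the image of $\ov H$ under an autoequivalence. By Lemma~\ref{nakayama} it lifts to an object $\bT$, the complex $\RHom(\bT,\bT)$ is concentrated in degree zero, and $\bH'$ is an $S$-free bigraded deformation of $\ov H$. The components of $\bH'$ of weight $s^i$ or $t^j$ are those of $\ov H$, and $[y,x]\in(\C\hbar+\C\bc)W$. By the converse to the PBW theorem quoted in \eqref{univ}, $\bH'$ is the algebra \eqref{relation} with parameters $(\hbar',\bc')$, where $\hbar'$ and $\bc'$ are linear forms in $\hbar$ and $\bc$.

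The endomorphism $\theta$ of $\bT$ is an element $\theta'\in\bH'$ of weight $st$, and $[\theta',x]=\hbar x$ for $x\in\h^*$. It reduces to $\sum x_iy_i$, since the autoequivalence is linear over $\C[\h\oplus\h^*]^W$. Thus $\theta'=\eu'+\zeta$ with $\zeta\in(\C\hbar+\C\bc)W$, and $[\zeta,x]=(\hbar-\hbar')x$ for all $x$. Comparing the coefficients of the elements of $W$ gives $\hbar'=\hbar$ and $\zeta\in S$.

By \eqref{period} and Lemma~\ref{zero}, $N=\RHom(\bT,\chi_\lambda\bR^{1-}_\lambda)$ reduces to $\C[\h]\otimes\lambda$. So $N$ is an $S$-free module with lowest Euler component $S\otimes\lambda$, and the map to $N$ from the standard module is an isomorphism by Lemma~\ref{nakayama}. We compute the action of $\theta'$ on this lowest component in two ways, from $\theta'=\eu'+\zeta$ and from the naturality of $\theta$. The result is
\[
-\bc'\kappa_\lambda+\zeta=-\bc\kappa_\lambda+\hbar\kappa_\lambda .
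\]
As this holds for all $\lambda$, we have $\bc'=\bc-\hbar$.

Finally, $\RHom(\bT,\bH)$ is perfect over $\bH'$ and the evaluation map $\bT\otimes^L\RHom(\bT,\bH)\to\bH$ is an isomorphism, because both statements hold modulo $(\hbar,\bc)$. So $\bT$ generates $\DD(\bH)$.
\end{proof}

Specialising and applying Rickard's theorem \cite{Ri}, we obtain for every $c$ an equivalence
\begin{equation}\label{Sigma}
\Sigma_c:\DD(H_c)\xrightarrow{\ \sim\ }\DD(H_{c-1}),\qquad
\Sigma_c(\bR^{1-}_\lambda|_c)\cong s^{\kappa_\lambda}\Delta_{c-1}(\lambda),
\end{equation}
which commutes with shifts of the Euler grading.

\section{Walls and category $\OO$}\label{S-wall}

\subsection{Reduction modulo $p$}\label{spread}
The objects $\bR^m_\lambda$ with $0<m<1$ and the object $\bT$ form a finite collection of bounded complexes of finitely generated projectives. They are defined over a finitely generated subring $\Lambda\subset\C$ containing $1/D$. We may assume the same of the finitely many maps and triangles used to construct them, of those that build $\bH$ from $\bT$, and of the generators and relations of $\bH'$ and its standard modules.

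At $\hbar=\bc=0$, the $\Ext$ groups between these objects are finitely generated over $\Lambda[\h\oplus\h^*]^W$. By generic freeness we may assume that they are free over $\Lambda$, so that they commute with base change. Lemma~\ref{nakayama}(1) holds over any field. Consequently Proposition~\ref{deform} for $0<w<1$, Proposition~\ref{shift} and \eqref{Sigma} remain true over each residue field $\kk$ of $\Lambda$. Note that \eqref{Sigma} then holds for {\it every} $c\in\kk$.

In \eqref{frob} and \eqref{march} we work over such a field $\kk$, of characteristic $p\equiv1\pmod D$, and we forget the grading by order. Let $\DD_Z\subset\DD(\ov H)$ consist of the complexes on whose cohomology $\h$ acts nilpotently.

\subsection{Lemma}\label{frob}
{\it There is a fully faithful triangulated functor $\Theta_0:\DD_Z\to\DD(H_0)$ such that $\Theta_0(s^dM)=s^{pd}\Theta_0(M)$ and $\Theta_0(\kk[\h]\otimes\lambda)=\Delta_0(\lambda)$.}

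\begin{proof}
We have $H_0=\mathcal A\ast W$, where $\mathcal A$ is the Weyl algebra. Choose the bases $x_i,y_i$ over $\mathbb F_p$. Then $\mathcal A$ is free over its centre $C=\kk[x_i^p,y_i^p]$, and $C\ast W$ is a copy of $\ov H$ with degrees multiplied by $p$. Let $I\subset C$ be the ideal generated by the $y_i^p$, and put $\mathcal A_k=\mathcal A/I^k\mathcal A$.

The action on polynomials identifies $\mathcal A_1$ with $\End_{\kk[x_i^p]}(\kk[\h])$. Since $p>n$, averaging gives a homogeneous $W$-invariant projection $\varepsilon_1\in\mathcal A_1$ of $\kk[\h]$ onto $\kk[x_i^p]$. Lift it to compatible idempotents $\varepsilon_k$ in the degree zero parts of the algebras $\mathcal A_k^W$. Then $\mathcal A_k\varepsilon_k\mathcal A_k=\mathcal A_k$, and the projective $C/I^k$-module $\varepsilon_k\mathcal A_k\varepsilon_k$ is free on $\varepsilon_k$, because both statements hold modulo the nilpotent ideal $I$.

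So $M\mapsto\mathcal A_k\varepsilon_k\otimes_CM$, for $k\gg0$, is an equivalence between the finitely generated graded $I$-power torsion modules over $C\ast W$ and those over $H_0$. It sends $\kk[x_i^p]\otimes\lambda$ to $\kk[\h]\otimes\lambda$. By the Artin--Rees lemma, on each side the bounded derived category of torsion modules is the full subcategory of complexes with torsion cohomology.
\end{proof}

\subsection{}\label{march}
For $1\leq j\leq p-1$ define $\Theta_j=\Sigma_{1-j}\circ\Theta_{j-1}:\DD_Z\to\DD(H_{-j})$. These functors are fully faithful. Put $m_j=j/(p-1)$; every wall in $[0,1]$ is one of the $m_j$.

\begin{prop}
For $0\leq j\leq p-1$ we have $\Theta_j(G^{m_j-}_\lambda)\cong s^{j\kappa_\lambda}\Delta_{-j}(\lambda)$. If $w=m_j$ is a wall, then $w=-j$ in $\kk$ and
\begin{equation}\label{match}
\Theta_j\big(s^{-w\kappa_\lambda}G^{w-}_\lambda\big)\cong s^{-w\kappa_\lambda}\Delta_w(\lambda).
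\end{equation}
\end{prop}

\begin{proof}
The second assertion follows from the first, since $j-pw=-w$. We prove the first by induction, the case $j=0$ being Lemmas~\ref{zero} and \ref{frob}. Let $j<p-1$. There is no wall strictly between $m_j$ and $m_{j+1}$, so by \eqref{Sigma} it suffices to show that
\begin{equation}\label{step}
\Theta_j(G^{m_j+}_\lambda)\cong s^{j\kappa_\lambda}\bR^{1-}_\lambda|_{-j}.
\end{equation}
A wall $w\in(0,1)$ equals $-j$ in $\kk$ precisely when $w=m_j$.

Suppose that $m_j$ is not a wall in $(0,1)$. Then $G^{m_j+}_\lambda=G_\lambda^{m_j-}$, while $\bR^{1-}_\lambda|_{-j}=\Delta_{-j}(\lambda)$ by Proposition~\ref{deform}(3). So \eqref{step} is the inductive hypothesis.

Suppose that $m_j=w$ is a wall in $(0,1)$. By Proposition~\ref{deform}, the family $s^{-w\kappa_\lambda}\bR^{1-}_\lambda|_w$ is dual to $s^{-w\kappa_\lambda}\Delta_w(\lambda)$. Passing to dual families in \eqref{match} therefore gives $\Theta_j(s^{-w\kappa_\lambda}G_\lambda^{w+})\cong s^{-w\kappa_\lambda}\bR_\lambda^{1-}|_w$, which is \eqref{step}.
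\end{proof}

\subsection{}\label{wall}
We return to $\C$. Fix $c>0$ and put
\[
\ov E_\lambda=s^{-c\kappa_\lambda}G_\lambda^{c-},\qquad \ov P=\bigoplus_\mu P_\mu(\ov E),\qquad \ov\sA=\End_0(\ov P)^{\mathrm{op}}.
\]
The algebra $\ov\sA$ is graded by order and has idempotents $e_\mu$.

\begin{thm}
The complex $\RHom_0(\ov P,\ov P)$ is concentrated in degree zero, and there is an isomorphism $\ov\sA\cong B_c$ preserving the $e_\mu$. The functor $\RHom_0(\ov P,-)$ is an equivalence from $\langle\ov E\rangle$ to the bounded derived category of finite dimensional graded $\ov\sA$-modules. It takes $\ov E_\lambda$ and $\ov E{}^\vee_\lambda$ to the standard and costandard modules.
\end{thm}

\begin{proof}
If $c$ is an integer or is not a wall, then $G^{c-}_\lambda=G^{c+}_\lambda$, by \eqref{period} and Lemma~\ref{zero} in the first case. So the family $\ov E$ is orthogonal, and the theorem follows from (O1). If $c>1$, then \eqref{period} identifies the families $\ov E$ for $c-1$ and $c$, up to powers of $st$, and $\Sigma_c$ identifies the standard families of $\OO_c$ and $\OO_{c-1}$. We may therefore assume that $c$ is a wall in $(0,1)$.

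Enlarge $\Lambda$ so that the constructions of $P_\mu(\ov E)$ and $P_c(\mu)$ by universal extensions are defined over it, and so that the finitely many groups $\Ext_0^i$ between the objects involved are free of finite rank. These constructions then commute with passage to $\kk$. By \eqref{match}, a fully faithful functor takes the reductions of $\ov E_\lambda$ and $P_\mu(\ov E)$ to those of the standard and projective objects of $\OO_c$. By (O2), it follows that $\RHom_0(\ov P,\ov P)$ and $\RHom_0(\ov P,\ov E_\lambda)$ are concentrated in degree zero.

Now consider isomorphisms between the two collections of data
\[
\big(\ov\sA,\ (e_\mu),\ (\Hom_0(\ov P,\ov E_\lambda))\big)\qquad\text{and}\qquad\big(B_c,\ (e_\mu),\ \text{the standard modules}\big).
\]
They form a scheme of finite type over $\Lambda$. Its fibre is nonempty at every closed point of characteristic $p\equiv1\pmod D$, and these points are dense by Dirichlet's theorem. By Chevalley's theorem the generic fibre is nonempty, so the data are isomorphic over $\C$. Since $\ov P$ generates $\langle\ov E\rangle$, the functor is an equivalence, and it preserves dual families.
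\end{proof}

\subsection{The vanishing theorem}\label{vanishing}
For a finite dimensional graded $\ov\sA$-module $V$, let $G(V)\in\langle\ov E\rangle$ be the corresponding object.

\begin{thm}
For every $c>0$ and every $V\neq0$, the complex $G(V)$ is a module and $\Psi G(V)$ is a Cohen--Macaulay sheaf of dimension $n-1$. In particular this holds for $G^m_\lambda$ and $\FF^m_\lambda$, for all slopes $m>0$.
\end{thm}

\begin{proof}
Consider two properties of a complex $\FF$ supported on $Z$:
\begin{enumerate}
\item[(a)] $\Psi^{-1}(\FF)$ has no cohomology in positive degrees;
\item[(b)] no derived fibre of $\FF$ has cohomology in degrees less than $1-n$.
\end{enumerate}
Both are preserved by extensions. Moreover (a) is preserved by $[1]$ and (b) by $[-1]$.

As $\ov\sA$ is quasi-hereditary, $V$ has a finite left resolution by modules with standard filtrations. So if all the $\FF^{c-}_\lambda$ satisfy (a), then so do all the $\Psi G(V)$, and in particular all the $\FF^{c+}_\lambda$. The objects of slope $0+$ satisfy (a) by Lemma~\ref{zero}. Increasing induction over the walls gives (a) in every case.

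Similarly, $V$ has a finite right resolution by modules with costandard filtrations. So if all the $\FF^{c+}_\lambda$ satisfy (b), then so do all the $\Psi G(V)$, and in particular all the $\FF_\lambda^{c-}$. For every integer $k\geq 0$, the objects of slope $k+$ satisfy (b) by Lemma~\ref{zero} and \eqref{period}. Decreasing induction gives (b) in every case.

Since $\Psi$ is right exact, (a) implies that $\FF=\Psi G(V)$ has no cohomology sheaves in positive degrees. With (b), this shows that $\FF$ is locally a complex of vector bundles in degrees $[1-n,0]$, and (H4) applies. Then $G(V)=R\Gamma(\PP^*\otimes\FF)$ has no cohomology in negative degrees either.
\end{proof}

Thus $\ov P$ is a module, and $G=\ov P\otimes_{\ov\sA}-$ and $\Psi G$ are exact functors. Forgetting the grading by order and using $\ov\sA\cong B_c$, we obtain the functor of Proposition~\ref{i-all}(1). We also obtain Theorem~\ref{i-sheaves}(1): the image of the map from a standard module to the corresponding costandard module is simple, so $s^{-c\kappa_\lambda}\II_\lambda^c$ is the value of $\Psi G$ on the simple module labelled by $\lambda$.

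\section{Filtrations on the objects of $\OO_c$}\label{S-filt}

\subsection{Standard modules}\label{standard}
We keep $c>0$ fixed throughout this section.

\begin{prop}
The Rees module of $(\Delta_c(\lambda),F)$ is $\bR^{c-}_\lambda/\sigma_c\bR^{c-}_\lambda$. Hence $F$ is good and $\gr_F\Delta_c(\lambda)\cong G^{c-}_\lambda$.
\end{prop}

\begin{proof}
Put $\bR=\bR^{c-}_\lambda$. By Theorem~\ref{vanishing} and Lemma~\ref{nakayama} it is an $S$-free module. Let $\pi$ be the product of the $\sigma_w$ over the walls $w\in(0,c)$. By Proposition~\ref{deform}(3),
\[
\bD(\lambda)\subseteq\bR\subseteq\bD(\lambda)[\pi^{-1}],
\]
and the part of $\bR$ of Euler degree zero is $S\otimes\lambda$. A homogeneous rational section of $\bD(\lambda)$ with Euler degree $d$, order $k$ and no pole along $\hbar=0$ has the form $u=\hbar^kf(\bc/\hbar)$ with $f(z)=O(z^k)$. We must show that $u\in\bR$ if and only if $f$ is admissible. If $u\in\bR$ then $\h^du\subseteq S\otimes\lambda$, so $f$ is admissible.

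For the converse let $0<w<c$, so that $\bR|_w=\bR^{w+}_\lambda|_w$. Suppose that a copy of $\mu$ in this module is killed by $\h$. By Proposition~\ref{deform}(2) it has Euler degree $w(\kappa_\lambda-\kappa_\mu)$. It therefore gives a nonzero map $s^{-w\kappa_\mu}\Delta_w(\mu)\to s^{-w\kappa_\lambda}\bR|_w$ of degree zero, and Proposition~\ref{deform}(1) forces $\mu=\lambda$. So $\h$ kills no nonzero vector of positive degree in $\bR|_w$, and $\h^d$ kills no nonzero vector of degree $d$.

Now let $f$ be admissible, and express $u$ in an $S$-basis of $\bR$. Poles can occur only along the lines $\sigma_w=0$ with $0<w<c$. The leading coefficient of such a pole would be a nonzero vector of degree $d$ in $\bR|_w$ killed by $\h^d$. So there are no poles, and $u\in\bR$.
\end{proof}

\subsection{}\label{algebra}
Write $\sigma=\sigma_c$ and $\bE_\lambda=s^{-c\kappa_\lambda}\bR^{c-}_\lambda$. By Lemma~\ref{nakayama}, the modules $P_\mu(\ov E)$ lift to small $S$-free modules $\bP_\mu$. Put
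\[
\bP=\bigoplus\bP_\mu,\qquad \sA=\End_0(\bP)^{\mathrm{op}},\qquad V_\lambda=\Hom_0(\bP,\bE_\lambda).
\]
By the same lemma, $\sA$ and $V_\lambda$ are $S$-free deformations of $\ov\sA$ and of its standard module, and the corresponding higher $\Ext$ groups vanish.

\begin{lem}
{\rm (1)} $\bP$ is a projective right $\sA$-module, and $\bP\otimes_\sA V_\lambda\cong\bE_\lambda$.

{\rm (2)} $V_\lambda\cong\sA e_\lambda/\sum_{\eta>\lambda}\sA e_\eta\sA e_\lambda$.

{\rm (3)} $\bP_\mu|_c\cong P_c(\mu)$. Thus $\bP|_c\otimes_{\sA|_c}-$ is an equivalence from finite dimensional $\sA|_c$-modules to $\OO_c$.
\end{lem}

\begin{proof}
Since $G$ is exact, each Euler component of $\ov P$ is projective over $\ov\sA$. So each Euler component of $\bP$, being $S$-free, is projective over $\sA$. The natural maps in (1) and (2) have $S$-free targets and are bijective modulo $(\hbar,\bc)$, so they are bijective.

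For (3), apply \eqref{mutate} to $\bP$ for all partitions, in decreasing order of $\kappa$. The reduction of the result lies in $\langle\ov E\rangle$ and is right orthogonal to it, so the result is zero. Thus $\bP\in\langle\bE\rangle$ and $\bP|_c\in\OO_c$. By specialisation and Theorem~\ref{wall}, $\RHom(\bP_\mu|_c,\Delta_c(\lambda))$ is concentrated in degree zero, where it has dimension $[\Delta_c(\lambda):L_c(\mu)]$. The vanishing shows that $\bP_\mu|_c$ is projective, since every object has a finite left resolution by objects with standard filtrations. The dimensions show that it is $P_c(\mu)$.
\end{proof}

\subsection{Theorem}\label{simple}
{\it Every nonzero $N\in\OO_c$ has a good filtration $\Gamma$ for which $\Psi(\gr_\Gamma N)$ is a Cohen--Macaulay sheaf of dimension $n-1$. For the simple modules, $\Psi(\gr_FL_c(\lambda))\cong\II^c_\lambda$.}

\begin{proof}
The algebra $\sA/\sigma\sA$ is the Rees algebra of a filtration on $\sA|_c$. Choose any good filtration on the $\sA|_c$-module $\Hom(\bP|_c,N)$, and let $U$ be its Rees module. By Lemma~\ref{algebra}, $\bP\otimes_\sA U$ has no $\hbar$-torsion and specialises to $N$ at $\hbar=1$. So it is the Rees module of a good filtration $\Gamma$ on $N$, and $\gr_\Gamma N=G(U/\hbar U)$. Theorem~\ref{vanishing} gives the first assertion.

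For $N=L_c(\lambda)$, take $U$ to be the $\hbar$-torsion-free quotient of $V_\lambda/\sigma V_\lambda$ determined by the surjection $\Delta_c(\lambda)\to L_c(\lambda)$. Then $\bP\otimes_\sA U$ is a quotient of $\bE_\lambda/\sigma\bE_\lambda$, so $\Gamma=F$ by Proposition~\ref{standard}. By Lemma~\ref{algebra}(3), $U$ has rank one over $\C[\hbar]$. Hence $U/\hbar U$ is the simple quotient of the standard $\ov\sA$-module, and the remark that ends \eqref{vanishing} applies.
\end{proof}

By \eqref{period} we have $\LL\otimes\II_\lambda^c\cong\chi_\lambda\II^{c+1}_\lambda$. Theorem~\ref{i-sheaves}(3) now follows by applying $\Psi^{-1}$ to Proposition~\ref{standard} and Theorem~\ref{simple} at the parameter $c+k$.

\subsection{Comparison with the $\Z$-algebra}\label{compare}
\begin{prop}
{\rm (1)} Let $c\notin\frac12+\Z$, and let $\Gamma$ be a good filtration on $N\in\OO_c$. If $\Psi(\gr_\Gamma N)$ is a Cohen--Macaulay sheaf of dimension $n-1$, then it is isomorphic to $\widehat\Phi_\Gamma(N)$.

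{\rm (2)} There is a good filtration $\Gamma$ on $N=\Delta_c(\sign)$ such that $\Psi(\gr_\Gamma N)$ is not a sheaf.
\end{prop}

\begin{proof}
(1) By \cite[Proposition~4.11]{GS2} there is a surjection $\Psi(\gr_\Gamma N)\to\widehat\Phi_\Gamma(N)$. Compare the $(n-1)$-dimensional cycles of the two sides. Each is independent of $\Gamma$ and additive in $N$. For $\widehat\Phi$ this is \cite[Lemma~2.7 and Corollary~6.10]{GS2}. For $\Psi$ it is already true of the class of $\gr_\Gamma N$ in the Grothendieck group of $\ov H$-modules on which $\h$ is nilpotent. The two cycles agree for standard modules by \cite[Lemma~6.3]{GS2}, and hence for $N$. So the kernel has dimension less than $n-1$. As a subsheaf of a Cohen--Macaulay sheaf of dimension $n-1$, it is zero.

(2) Put $\Gamma_{-1}=0$, $\Gamma_0=\h^*\C[\h]\otimes\sign$ and $\Gamma_1=N$. Then $\Gamma_1/\Gamma_0$ is a copy of $\sign$ in $\gr_\Gamma N$ that is killed by $\h\oplus\h^*$. Suppose that $\FF=\Psi(\gr_\Gamma N)$ is a sheaf, so that $\gr_\Gamma N=\Hom(\PP,\FF)$. A map $\PP\to\FF$ killed by $\h\oplus\h^*$ factors through $\PP/(\h\oplus\h^*)\PP$. Since $\PP$ is a quotient of $\OO_X\otimes\C[\h\oplus\h^*]$, the group $W$ acts trivially on that sheaf. So the map is $W$-invariant, which is a contradiction.
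\end{proof}

\section{Bigraded characters}\label{S-char}

\subsection{}\label{koszul}
To compute characters we must identify the grading of $\ov\sA$ by order. Up to shifts it is half the Koszul grading. We keep the notation of \eqref{algebra} and let $\mathfrak r$ be the radical of $\ov\sA$.

\begin{prop}
There are real numbers $b_\lambda$ such that $e_\mu(\mathfrak r^k/\mathfrak r^{k+1})e_\lambda$ is concentrated in order $(k+b_\mu-b_\lambda)/2$, for all $k,\lambda,\mu$.
\end{prop}

\begin{proof}
Put $\sB=\sA/\hbar\sA$, a free $\C[\sigma]$-module with $\sB/\sigma\sB=\ov\sA$. Let $K=\bigoplus\C e_\lambda$, and choose a graded $K$-bimodule $Y\subset\sB$ lifting $\mathfrak r/\mathfrak r^2$. Then $K$, $Y$ and $\sigma$ generate $\sB$. Filter $\sB$ by
\[
\sB^{\geq k}=\sum_{i+2j\geq k}\sigma^jY^i\qquad(Y^0=K),
\]
and let $\sB'$ be the associated graded algebra. It is graded both by order and by $k$, which we call length.

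{\it Step 1: $\sB'$ is free over $\C[\sigma]$, and $\sB'/\sigma\sB'=\gr_{\mathfrak r}\ov\sA$.} Choose elements $u_i\in Y^{k_i}$ giving a basis of $\gr_{\mathfrak r}\ov\sA$ and homogeneous for the order. They form a $\C[\sigma]$-basis of $\sB$. A quadratic relation of $\gr_{\mathfrak r}\ov\sA$, evaluated in $\sB$, lies in $\sB^{\geq3}+\sigma K$. By (O4), $\sB'/\sigma\sB'$ is therefore a quotient of $\gr_{\mathfrak r}\ov\sA$, and the symbols of the $\sigma^ju_i$ span $\sB'$. So, for every $l$, the elements $\sigma^ju_i$ with $2j+k_i\geq k$ span $\sB^{\geq k}$ modulo $\sB^{\geq l}$. As $\mathfrak r$ is nilpotent, $\sB^{\geq l}\subseteq\sigma^k\sB$ for large $l$. These elements are thus a basis of $\sB^{\geq k}$, which proves the claim.

{\it Step 2: $\sB'\otimes_{\C[\sigma]}\C(\sigma)$ is a product of matrix algebras, one for each partition.} The algebra $\sB'/\sigma\sB'\cong B_c$ is quasi-hereditary, and its heredity chain lifts. Indeed, for $\lambda$ maximal we have $e_\lambda\sB'e_\lambda=\C[\sigma]$, and the map $\sB'e_\lambda\otimes_{\C[\sigma]}e_\lambda\sB'\to\sB'$ is injective with free cokernel because it is injective modulo $\sigma$. One then continues with the cokernel. So $\sB'\otimes\C(\sigma)$ is split quasi-hereditary for the order $<$.

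The endomorphism $\theta$ of $\bP$ is a central element $z$ of $\sA$, acting on $V_\lambda$ by $-\kappa_\lambda\sigma$. By Lemma~\ref{algebra}(2),
\[
(z+\kappa_\lambda\sigma)e_\lambda\in\sum_{\eta>\lambda}e_\lambda\sB e_\eta\cdot e_\eta\sB e_\lambda .
\]
Both factors on the right lie in $\sB^{\geq1}$. Hence $z\in\sB^{\geq2}$, and its symbol of length two is a central element of $\sB'$ satisfying the same relation. This element acts by $-\kappa_\lambda\sigma$ on the standard and costandard modules labelled by $\lambda$. Over $\C(\sigma)$ these modules can then have no composition factor with label $\mu<\lambda$. So they are simple, and the claim follows.

{\it Step 3: every $\C[\sigma]$-linear derivation $\partial$ of $\sB'$ is inner.} The centre of $\sB'$ is a saturated submodule, whose rank is the number of partitions of $n$. By (O3) it maps onto the centre of $\sB'/\sigma\sB'$. We may assume that $\partial$ is homogeneous. By Step~2, $\sigma^l\partial=\mathrm{ad}\,u$ for some $u\in\sB'$ and $l\geq0$. If $l>0$ then $u$ is central modulo $\sigma$. After subtracting a central element we can divide $u$ by $\sigma$, and so reduce $l$.

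Apply Step~3 to the derivation $\partial=(\text{length})-2(\text{order})$, which kills $\sigma$. It preserves length, so $\partial=\mathrm{ad}\,u$ with $u$ of length zero, say $u=-\sum b_\lambda e_\lambda$. Taking real parts of the $b_\lambda$ gives the proposition.
\end{proof}

Put $\ov L_\mu=s^{-c\kappa_\mu}\gr_FL_c(\mu)$. The standard module is a quotient of $\ov\sA e_\lambda$, and the costandard module is dual to a quotient of $e_\lambda\ov\sA$. Using the duality in (O1), we obtain in the Grothendieck group
\begin{equation}\label{prelim}
v^{b_\lambda}[\ov E_\lambda]=\sum_\mu d_{\lambda\mu}(v)\,v^{b_\mu}[\ov L_\mu],\qquad
v^{b_\lambda}[\ov E{}^\vee_\lambda]=\sum_\mu d_{\lambda\mu}(v^{-1})\,v^{b_\mu}[\ov L_\mu].
\end{equation}
It remains to find the $b_\lambda$. We do this by expanding the Euler form to second order at $v=1$.

\subsection{Fock space}\label{fock}
Identify the Schur function $\mathsf s_\lambda$ with the semi-infinite wedge with indices $\lambda_i-i$, and let $\psi_i,\psi^*_i$ be the usual fermionic operators. Multiplication by the power sum $p_k$ is $\sum_i\psi_{i+k}\psi_i^*$, and its transpose is written $p_k^\perp$. For $k\geq1$ and $d\in\Z$ put
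\[
Q_{k,d}=\sum_{i\in\Z}\psi_{i+k}\psi^*_i\,\psi_{i+d}\psi^*_{i+d+k},
\]
acting on symmetric functions of degree $n$. This operator lowers $\kappa$ by $kd$, so it vanishes when $|d|>n(n-1)$. Its transpose is $Q_{k,-d}$, and $\sum_dQ_{k,d}=p_kp_k^\perp$. The operator $Q_{k,0}$ is diagonal and counts hooks of length $k$. Anticommuting the two factors $\psi$ shows that
\begin{equation}\label{anti}
Q_{k,d}=-Q_{d,k}\qquad\text{for } k,d\geq1.
\end{equation}
For an integer $e\geq1$ set
\[
\rho=\sum_{k\geq1}\ \sum_{d\geq1,\ e\mid d}Q_{k,d},\qquad\omega=\sum_{k\geq1,\ e\mid k}Q_{k,0}.
\]

\begin{lem}
The operator $\omega$ commutes with $\rho$ and with its transpose $\rho^t$. The operator $\omega-\rho-\rho^t$ commutes with $\sum_df(d)Q_{k,d}$, for every $k$ and every function $f$ of period $e$.
\end{lem}

\begin{proof}
The eigenvalue of $\omega$ on $\mathsf s_\lambda$ is the $e$-weight of $\lambda$. By \eqref{anti}, $\rho$ moves indices by multiples of $e$, so it preserves $e$-cores and hence $e$-weights.

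Again by \eqref{anti}, $\omega-\rho-\rho^t=\sum_{e\mid l}p_lp_l^\perp$. It is enough to take $f(d)=\zeta^d$ with $\zeta^e=1$. Then
\[
\sum_d\zeta^dQ_{k,d}=\Big(\sum_i\zeta^{-i}\psi_{i+k}\psi_i^*\Big)\Big(\sum_j\zeta^{j}\psi_j\psi^*_{j+k}\Big).
\]
For $\zeta=1$ this is $p_kp_k^\perp$, which commutes with every $p_lp_l^\perp$. For $\zeta\neq1$ and $e\mid l$, both factors commute with $p_l$ and $p_l^\perp$. Indeed the underlying infinite matrices commute by periodicity. A central term can occur only when $k=l$, and it is then a multiple of $\sum_{j=1}^l\zeta^j=0$.
\end{proof}

\subsection{}\label{gram}
Use the variables $a$ and $v=\exp\ep$ from \eqref{nu}, so that the exponent of $a$ is the Euler degree. Let $\langle M,N\rangle$ be the graded Euler characteristic of $\RHom(M,N)$, multiplied by $(1-a/v)/(1-av)$. This form is linear in $N$, and it inverts $a$ and $v$ in $M$. Put $\beta_\lambda(m)=\sum_{x\in\lambda}\lfloor mh(x)\rfloor$.

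For a wall $w>0$ with denominator $e$, define the classes
\[
\xi^\pm_\lambda=a^{-w\kappa_\lambda}v^{\beta_\lambda(w-)}[G^{w\pm}_\lambda],\qquad\text{and write}\qquad\xi^-_\lambda=\sum_\mu R_{\mu\lambda}(v)\,\xi^+_\mu .
\]

\begin{prop}
For every slope $m>0$, the Gram matrix of the classes $v^{\beta_\lambda(m)}[G^m_\lambda]$ is congruent modulo $\ep^3$ to
\begin{equation}\label{gram-eq}
\exp\Big(2\ep\sum_{k\geq1}\ \sum_{l,d\in\Z,\ l>md}a^{kl}Q_{k,d}\Big).
\end{equation}
For every wall $w>0$ we have $R\equiv\exp(2\ep\rho)$ modulo $\ep^3$.
\end{prop}

\begin{proof}
Let $m=0+$. By the Koszul resolution, the Gram matrix is that of the substitution
\[
p_k\ \longmapsto\ p_k\,(1-a^kv^{-k})/(1-a^kv^k)
\]
in the Schur basis. Its logarithm is $2\ep\sum_{k,l\geq1}a^{kl}p_kp_k^\perp$ modulo $\ep^3$. This agrees with \eqref{gram-eq}, since the extra terms there, which have $l=0$ and $d<0$, cancel by the transpose of \eqref{anti}.

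Both sides are constant between walls. So assume \eqref{gram-eq} for $m=w-$, and put
\[
g=\sum_{k\geq1}\ \sum_{l>wd}a^{k(l-wd)}Q_{k,d}.
\]
Only positive powers of $a$ occur in $g$, and the coefficient of $Q_{k,d}$ has period $e$ in $d$. All congruences below are modulo $\ep^3$. The Gram matrix of the $\xi^-_\lambda$ is congruent to $\exp(2\ep(\rho+g))$. By Proposition~\ref{exist}, its constant term in $a$ is $R$. Hence $R\equiv\exp(2\ep\rho)$.

The jump $\beta_\lambda(w+)-\beta_\lambda(w-)$ is the eigenvalue of $\omega$ on $\mathsf s_\lambda$. So the classes $a^{-w\kappa_\lambda}v^{\beta_\lambda(w+)}[G^{w+}_\lambda]$ are obtained from the $\xi^-_\lambda$ by the matrix $R^{-1}v^\omega$. Their Gram matrix is congruent to
\[
\exp(-\ep\omega)\exp(2\ep\rho^t)\exp(2\ep(\rho+g))\exp(-2\ep\rho)\exp(\ep\omega).
\]
By the Baker--Campbell--Hausdorff formula and $[\omega,\rho^t]=0$, the logarithm of this product is congruent to
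\[
2\ep(\rho^t+g)-2\ep^2[\omega-\rho-\rho^t,\,g].
\]
The commutator vanishes by Lemma~\ref{fock}. Removing the factors $a^{-w\kappa_\lambda}$ gives \eqref{gram-eq} for $m=w+$.
\end{proof}

\subsection{Theorem}\label{characters}
{\it Let $c>0$, and define $\nu_\lambda$ by \eqref{nu}. Then $\ch\gr_F\Delta_c(\lambda)=\St^{c-}_\lambda$ and
\[
\nu_\lambda\St^{c\mp}_\lambda=\sum_\mu d_{\lambda\mu}(v^{\pm1})\,\nu_\mu\ch\gr_FL_c(\mu).
\]
For every slope $m>0$, the Schur coefficients of $\St_\lambda^m$ lie in $\mathbb N[(st)^{-1}][[s]]$.}

\begin{proof}
The first and last assertions follow from Proposition~\ref{standard} and \eqref{stable-def}. The displayed formula is trivial unless $c$ is a wall, so take $w=c$ in \eqref{gram}. Define real numbers $\gamma_\lambda$ by $v^{b_\lambda}[\ov E_\lambda]=v^{\gamma_\lambda}\xi^-_\lambda$, and let $\gamma$ be the corresponding diagonal matrix. Let $\mathsf d(v)$ be the matrix with $(\mu,\lambda)$-entry $d_{\lambda\mu}(v)$. By \eqref{prelim},
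\[
R=v^\gamma\,\mathsf d(v^{-1})^{-1}\mathsf d(v)\,v^{-\gamma}.
\]
The logarithm of $\mathsf d(v^{-1})^{-1}\mathsf d(v)$ is an odd function of $\ep$. Comparing the coefficients of $\ep$ and $\ep^2$ in $\log R$ with Proposition~\ref{gram} gives
\[
\mathsf d'(1)=\mathsf d(1)\rho\qquad\text{and}\qquad[\gamma,\rho]=0.
\]

We claim that any diagonal matrix $\delta$ commuting with $\rho$ satisfies $\delta_\lambda=\delta_\mu$ whenever $d_{\lambda\mu}\neq0$. Suppose that $\lambda\neq\mu$. Then $d_{\lambda\mu}\in v\mathbb N[v]$, so
\[
0\neq d'_{\lambda\mu}(1)=\sum_{\eta<\lambda}d_{\eta\mu}(1)\rho_{\eta\lambda}.
\]
Choose $\eta$ giving a nonzero term. Then $\delta_\lambda=\delta_\eta$, and $\delta_\eta=\delta_\mu$ by induction on $\kappa_\lambda$. This proves the claim.

Apply the claim to $\delta=\omega-\gamma$. Since $\beta_\lambda(c)=\beta_\lambda(c+)$, we have $\nu_\lambda=v^{\delta_\lambda+b_\lambda}s^{-c\kappa_\lambda}$. Multiplying \eqref{prelim} by $v^{\delta_\lambda}$ and taking characters gives the formula.
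\end{proof}

\subsection{An example}
The theorem computes all the characters recursively, starting from $\St^{0+}_\lambda=\ch(\C[\h]\otimes\lambda)$, which we abbreviate to $\St_\lambda$. Let $n=3$ and $c=2/3$. For denominator $3$ the nonzero off-diagonal decomposition numbers are $d_{3,21}=d_{21,111}=v$, and for denominator $2$ the only one is $d_{3,111}=v$. Put $u=t^{-1}-s$. Crossing the walls $1/3$ and $1/2$ gives
\[
\St^{c-}_{111}=\St_{111},\qquad \St^{c-}_{21}=\St_{21}+u\,\St_{111},\qquad
\St^{c-}_3=\St_3+u\,\St_{21}+u(s/t-s)\St_{111}.
\]
Here $\nu_{21}/\nu_3=a^2v^{-1}$ and $\nu_{111}/\nu_3=a^4$. Therefore
\[
\ch\gr_FL_{2/3}(\triv)=\St_3^{c-}-\frac st\,\St^{c-}_{21}+\frac{s^3}t\,\St^{c-}_{111}
=t^{-1}\big((s+t)\,\mathsf s_3+\mathsf s_{21}\big).
\]
One can also see this from \eqref{i-filt}. The linear forms and the quadratic invariant remain admissible after division by $z-1/3$, so they lie in $F_{-1}$.

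\section*{Index of Notation}
{\small
\noindent
\begin{tabular}{ll@{\qquad\qquad}ll}
$a$, $v$, $\nu_\lambda$ & \eqref{i-char} & $\bH$, $\ov H$, $S$, $\sigma_c$, $\kappa_\lambda$, $D$, walls, slopes & \eqref{univ}\\
$\ov\sA$, $\ov P$, $\ov E_\lambda$ & \eqref{wall} & $\II^c_\lambda$ & \eqref{i-sheaves}\\
$\sA$, $\bP$, $V_\lambda$ & \eqref{algebra} & $Q_{k,d}$, $\rho$, $\omega$ & \eqref{fock}\\
$B_c$, $d_{\lambda\mu}(v)$ & \eqref{catO} & $\bR^m_\lambda$, $\bE_\lambda$ & \eqref{deform}\\
$E^\vee$, $\langle E\rangle$, $P_\mu(E)$ & \eqref{except} & $\RHom_0$, small objects & \eqref{nakayama}\\
$F$, the filtration & \eqref{i-filt} & $\theta$, $\eu$ & \eqref{euler}\\
$\FF^m_\lambda$, $\St^m_\lambda$; $G^m_\lambda$ & \eqref{stable-def}; \eqref{exist} & $X$, $Z$, $C_\mu$, $N_\mu$, $\chi_\mu$, $\Psi$ & \eqref{hilb}
\end{tabular}}

\end{document}
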